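# Superlinear convergence from subgradients alone for every tame convex function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic black-box method that uses only function values and arbitrary subgradients. On every semialgebraic or subanalytic convex function that attains its minimum, it reaches accuracy $\varepsilon$ in $O(\log\log(1/\varepsilon))$ oracle calls. Every call is counted. The method needs no growth condition, uniqueness, strict complementarity, warm start, or knowledge of the optimal value. The proof moves the "lemma of alternatives" of Charisopoulos and Davis from the space of points to the space of affine vector fields.

## 1. The problem and the results

Let $f:\mathbb R^d\to\mathbb R$ be convex, with minimum value $f^*$. Given $x$, an oracle returns $f(x)$ and an arbitrary $v\in\partial f(x)$. For general convex functions, linear convergence is the best possible worst-case rate [NY]. A long-standing problem asks for a black-box method that converges superlinearly on the structured nonsmooth functions that arise in applications. Mifflin and Sagastizábal [MS2] recount its history. Lewis and Wylie [LW] call it "an elusive goal", noting that faster methods "depend either on problem structure or on analyses that elide sequences of 'null' steps".

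### Best previous results

- Lemaréchal and Mifflin [LM] gave a superlinear method for $d=1$.
- The $\mathcal{VU}$-algorithm [MS1] is superlinear under regularity assumptions, counting only serious steps.
- Lewis and Wylie [LW] obtain local quadratic convergence for finite maxima of smooth functions. They need Hessians, affinely independent gradients, strict complementarity, and one starting point in each smooth piece. They leave globalization and a first-order analogue to future work.
- Charisopoulos and Davis [CD] obtain local superlinear convergence from subgradients when $f$ is semismooth and *sharp* (it grows linearly) and $f^*$ is known.
- Gebken and Ulbrich [GU] treat an isolated minimizer with growth of order $m$, using derivatives of order at least $m$. Their rate is superlinear in serious steps for lower-$C^2$ functions, and in oracle calls for certain finite maxima.

For a first-order oracle and non-sharp nonsmooth functions of several variables, the rates I know of in total oracle calls are linear or nearly linear [DJ, ZS, LZ]. This is so even for a strongly convex maximum of finitely many smooth functions.

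### What is new

*Definable* will mean globally subanalytic. Call a convex function $f:\mathbb R^d\to\mathbb R$ **tame** if it has a minimizer $\bar x$ and one of the following holds.

- **(T1)** The restriction of $f$ to each closed ball is definable.
- **(T2)** There are a definable function $p$, exponents $m'>m\ge1$, and $C>0$ such that, near $\bar x$,
$$f(x)-f^*\ge C^{-1}|x-\bar x|^m,\qquad |f(x)-p(x)|\le C|x-\bar x|^{m'}.$$

Condition (T1) covers all semialgebraic functions, as well as finite maxima and largest eigenvalues of analytic data. Condition (T2) covers convex finite maxima and largest eigenvalues of $C^3$ data under quadratic growth: obtain $p$ by replacing the data with their Taylor polynomials.

**Theorem 1.** There is a deterministic first-order method, whose only input is $d$, with the following property. For every tame $f$ there is $Q>1$ such that, whichever subgradients the oracle returns, the query points $x_i$ satisfy
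$$\min_{i\le k}f(x_i)-f^*\le \exp(-Q^k)\qquad\text{for all large }k.$$
The first $k$ queries take $\operatorname{poly}(d,k)$ real operations (arithmetic, comparison, rounding, $\exp$ and $\log$).

**Corollary 2.** Let $f,\varphi:\mathbb R^d\to\mathbb R$ be convex and satisfy (T1). Suppose $\min\{f(x):\varphi(x)\le0\}$ is attained and a point with $\varphi<0$ is given. Then a feasible $\varepsilon$-optimal point can be found in $O(\log\log(1/\varepsilon))$ first-order calls.

This includes every semidefinite program with attained optimum and a given strictly feasible point, at one extreme eigenpair per call. Without strict complementarity, the recent superlinear interior-point method of [MST] assumes a uniform predictor regularity condition. Renegar's algebraic algorithm [R] has $\log\log$ dependence on $\varepsilon$, but needs an explicit formula and has a cost bound exponential in $d$.

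The rate in Theorem 1 cannot be improved, except for the value of $Q$.

**Proposition 3.** For every deterministic first-order method there are a tame $f:\mathbb R\to\mathbb R$ and $C>0$ such that $f(x_k)-f^*\ge\exp(-C3^k)$ for all $k$.

These are asymptotic results in exact arithmetic. The constants depend on the problem and can be very large, and I make no claim of practical efficiency. Unlike [LW, CD, GU], I treat only convex functions.

### The idea

In [CD], each oracle answer gives an approximate linear equation for the minimizer, namely $f(x)-f^*\approx\langle v,x-\bar x\rangle$. Each step either makes superlinear progress or raises the rank of the linear system. Without sharpness, this equation is too inaccurate.

We replace it by an Euler identity
$$\gamma\,(f(x)-f^*)\approx\langle v,W(x-\bar x)\rangle ,$$
which is linear in the unknowns $(W,W\bar x,f^*)$. Sharp minima have $W=I$, and positive definite quadratics have $W=I/2$. The factor $\gamma$ accounts for degeneracy. For $\max(x,0)+x^2$ we have $W=1/2$, with $\gamma=1$ on the left and $\gamma=1/2$ on the right. In general, $\gamma$ can be read off from the size of $f(x)$.

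The method fits an affine vector field to these equations and uses its flow to shrink a sublevel set. Either this makes superlinear progress, or it exposes a robustly independent new equation. The second alternative can occur only $O(d^2)$ times in a row.

Several other ingredients have precedents. Lemma 4 is a nonsmooth relative of Schulz's normal form [S]. The finitely many values of $\gamma$ resemble the characteristic exponents of [KMP]. Optimistic selection from a least-squares ellipsoid, with a determinant potential, comes from linear bandits [DHK].

## 2. Geometry of tame convex functions

Write $B$ for the closed unit ball and $|\cdot|$ for the Euclidean or Frobenius norm. Put $\sigma(w)=1+|w|$ and $N=d^2+d+1$. We use three standard facts [DM, M].

- **(D1)** Definable sets include the semialgebraic sets and are closed under first-order formulas. A definable family of nonempty sets has a definable selection.
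- **(D2)** As $h\downarrow0$, a definable function of $h$ is either eventually zero or equal to $(c+o(1))h^\nu$, with $c\ne0$ and $\nu\in\mathbb Q$. In particular, it converges if it is bounded. If it tends to zero, it is eventually at most $h^\eta$ for some $\eta>0$.
- **(D3)** In a definable family of functions of $h$, only finitely many such exponents $\nu$ occur.

In this section $f$ is tame and coercive. We normalize $\bar x=0$ and $f^*=0$.

**Lemma 4 (rescaling).** There is a positive semidefinite symmetric matrix $W$ with rational eigenvalues such that $F_h(z)=f(h^Wz)/h$ has the following properties.

(a) There are $c\in\mathbb R^d$, $r\in(0,1]$ and $R_0$ such that, for small $h$,
$$c+rB\subset\{F_h\le1\},\qquad \{F_h\le3\}\subset R_0B.$$

(b) For each $\rho>0$ there are a definable function $P_h(z)$ of $(h,z)$ and a rational $\eta_0>0$ such that $|F_h-P_h|\le h^{\eta_0}$ on $(\rho+1)B$ for small $h$.

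*Proof.* Let $K_h=\{f\le h\}$. Convexity gives $K_{3h}\subset3K_h$. In case (T1), put $C_h=K_h$. In case (T2), choose a small ball $U$ about $0$ on which $|f-p|\le f/2$, and put $C_h=\operatorname{conv}\{x\in U:p(x)\le h/2\}$. In both cases, for small $h$, the sets $C_h$ form a nested definable family of convex sets with $K_{h/3}\subset C_h\subset K_h$.

Let $\|\cdot\|_h$ be the gauge of $C_h-C_h$. It is a norm, and it is nondecreasing as $h\downarrow0$. By (D2), each $x\ne0$ has a rational exponent $a(x)\ge0$ such that $h^{a(x)}\|x\|_h$ has a finite positive limit.

The sets $\{0\}\cup\{x:a(x)\le a\}$ are subspaces, so they form a finite chain. Split this chain orthogonally, and let $W$ act on each summand as multiplication by the corresponding exponent.

For each $z$, the function $\|h^Wz\|_h$ is bounded and definable. Its limit $\|z\|_0$ is a seminorm that is positive on every eigenvector of $W$. For $0<\mu\le1$,
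$$\|\mu^Wz\|_0=\lim_{h\downarrow0}\|(\mu h)^Wz\|_h\le\lim_{h\downarrow0}\|(\mu h)^Wz\|_{\mu h}=\|z\|_0 .$$
So the kernel of $\|\cdot\|_0$ is invariant under $\mu^W$, and hence under $W$. It contains no eigenvector, so it is zero.

Pointwise convergence of these convex functions is uniform on the unit sphere. Hence the sets $h^{-W}C_h$ are uniformly bounded, and their widths are bounded below in every direction. By John's theorem, they contain balls of a fixed radius $2r$. Choose the centers definably, and let $c$ be their limit. Since $C_h\subset K_h$ and $K_{3h}\subset9C_h$, part (a) follows.

For (b), take $P_h=F_h$ in case (T1). In case (T2), take $P_h(z)=p(h^Wz)/h$. For bounded $z$, the point $h^Wz$ lies in a fixed multiple of $K_h-K_h$, so $|h^Wz|=O(h^{1/m})$. Thus $|F_h-P_h|=O(h^{m'/m-1})$. ∎

Given $\rho\ge R_0+2$, let $\Gamma_h$ be the set of pairs $(z,w)$ with $|z|\le\rho$ and
$$P_h(z')\ge P_h(z)+\langle w,z'-z\rangle-2h^{\eta_0}\qquad(|z'|\le\rho+1).$$
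This family is definable. It contains every pair with $|z|\le\rho$ and $w\in\partial F_h(z)$. Each of its pairs satisfies
$$F_h(z')\ge F_h(z)+\langle w,z'-z\rangle-4h^{\eta_0}\qquad(|z'|\le\rho+1).\tag{1}$$
Taking $z'=0$ shows that $F_h(z)/\sigma(w)$ is uniformly bounded on $\Gamma_h$.

For a positive integer $q$, let $\gamma_h(u)$ be the element of $\{0,1/q,\dots,1\}$ nearest to
$$1-\frac{\log\max(u,1)}{\log(1/h)},$$
with ties broken upward. This is a semialgebraic function of $(h,u)$, because its thresholds are rational powers of $h$.

**Lemma 5 (Euler identity).** For each $\rho\ge R_0+2$ there are $q$ and $\eta>0$ with the following property. For small $h$, if $|z|\le\rho$, $w\in\partial F_h(z)$, $|t|\le2$ and $u=F_h(z)+t$, then
$$|\langle w,Wz\rangle+t-\gamma_h(u)u|\le h^\eta\sigma(w).$$

*Proof.* By (D3), choose $q$ so that $q\nu\in\mathbb Z$ whenever $P_h(z)\asymp h^{-\nu}$ for some fixed $z\in\rho B$. Put
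$$\Delta=\frac{\langle w,Wz\rangle+t-\gamma_h(u)u}{\sigma(w)}.$$
Consider the supremum of $|\Delta|$ over $(z,w)\in\Gamma_h$, $|t|\le2$ and $|u-t-P_h(z)|\le h^{\eta_0}$. It is a bounded definable function of $h$. By (D2), it suffices to show that it tends to zero. By (D1), it suffices to show that $\Delta\to0$ along every definable selection $z(h),w(h),t(h),u(h)$.

Along such a selection, $\sigma=\sigma(w(h))$ is asymptotic to a positive multiple of $h^{-\nu}$ for some $\nu\ge0$. By (D2) and Lemma 4(b), the following limits exist:
$$z(h)\to z_0,\qquad w(h)/\sigma\to\omega,\qquad F_h(z(h))/\sigma\to a\ge0.$$

Fix $\mu$ near $1$ and apply (1) with $z'=\mu^Wz(\mu h)$. Since $F_h(z')=\mu F_{\mu h}(z(\mu h))$, dividing by $\sigma$ and taking limits gives
$$a\mu^{1-\nu}\ge a+\langle\omega,(\mu^W-I)z_0\rangle .$$
Equality holds at $\mu=1$, so the derivatives agree there: $\langle\omega,Wz_0\rangle=(1-\nu)a$. Writing $\gamma=\gamma_h(u(h))$, we obtain
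$$\Delta=(1-\nu-\gamma)a+(1-\gamma)t/\sigma+o(1).$$

If $\nu=0$, then $u$ is bounded, so $\gamma=1$ eventually and $\Delta\to0$. If $\nu>0$ and $a=0$, again $\Delta\to0$.

Suppose finally that $\nu>0$ and $a>0$, so that $u\asymp h^{-\nu}$. Fix $\epsilon\in(0,1)$ with $\epsilon|c-z_0|\le a/2$, and let $z^\circ=(1-\epsilon)z_0+\epsilon c$. By (1),
$$F_h(z^\circ)\ge(a/2-o(1))\sigma.$$
For small $h$, the point $z^\circ$ is also a convex combination of $z(h)$ and a point of $c+rB$. Hence $F_h(z^\circ)\le F_h(z(h))+1$.

Therefore $P_h(z^\circ)\asymp h^{-\nu}$, and so $q\nu\in\mathbb Z$. Moreover $\nu\le1$, because $F_h=O(1/h)$ on $\rho B$. Thus $\gamma=1-\nu$ for small $h$, and $\Delta\to0$. ∎

The next lemma shows that one fixed net detects all linear relations among these equations, at every small scale. Put
$$\psi(z,w)=(wz^{\mathsf T},w,1)/\sigma(w)\in\mathbb R^N.$$
For $\xi=(M,b,t)$, we have $\xi\cdot\psi(z,w)=(\langle w,Mz+b\rangle+t)/\sigma(w)$.

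**Lemma 6 (a fixed net suffices).** There are $\delta,\eta,C>0$ with the following property for small $h$. Suppose every point of $(R_0+2)B$ is within $\delta^2$ of one of finitely many points $z_i$, and let $w_i\in\partial F_h(z_i)$. Then, for all $\xi\in\mathbb R^N$, $|z|\le R_0+1$ and $w\in\partial F_h(z)$,
$$|\xi\cdot\psi(z,w)|\le C\max_i|\xi\cdot\psi(z_i,w_i)|+Ch^\eta|\xi|.$$

*Proof.* Take $\rho=R_0+2$. Consider all limit points $(z,\psi)$, as $h\downarrow0$, of the uniformly bounded sets
$$\Psi_h=\{(z,\psi(z,w)):(z,w)\in\Gamma_h\}.$$
Let $V$ be the span of the vectors $\psi$ from those limit points with $|z|<\rho$. Choose such limit points $(z^j,\psi^j)$ whose vectors $\psi^j$ form a basis of $V$. Choose $R_0+1<R_1<R_2<\rho$ with all $|z^j|<R_1$.

By compactness and (D2), there is $\eta>0$ such that, for small $h$,
$$\operatorname{dist}(\psi(z,w),V)\le h^\eta\qquad\text{for }(z,w)\in\Gamma_h,\ |z|\le R_2.\tag{2}$$

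The distance from $(z^j,\psi^j)$ to $\Psi_h$ is definable and has lower limit zero, so it tends to zero. Hence there is $c_1>0$ such that, for small $h$, every unit vector $\xi\in V$ satisfies
$$|\xi\cdot\psi(z,w)|\ge c_1\quad\text{for some }(z,w)\in\Gamma_h\text{ with }|z|\le R_1.\tag{3}$$

Put $D=3\rho+1$ and $K=(2D+4)/r$. Choose $\delta>0$ with
$$K\delta\le1,\qquad(D+1)\delta\le R_2-R_1,\qquad(KD+2)\delta<c_1.$$
We claim that, for small $h$,
$$\max_{i:\,|z_i|\le R_2}|\xi\cdot\psi(z_i,w_i)|\ge\delta|\xi|\qquad(\xi\in V).\tag{4}$$

Suppose a unit vector $\xi=(M,b,t)$ violates (4). Take $(z,w)$ from (3), changing the sign of $\xi$ if necessary so that $\xi\cdot\psi(z,w)\ge c_1$. Define the $2$-Lipschitz map
$$E(x)=Mx+b-K\delta(x-c).$$
Then $|E(z)|\le D$. Take a net pair $(z',w')$ with $|z'-z-\delta E(z)|\le\delta^2$. It satisfies $|z'-z|\le(D+1)\delta$, and hence $|z'|\le R_2$.

Adding (1) to the subgradient inequality at $z'$ gives $\langle w'-w,z'-z\rangle\ge-4h^{\eta_0}\ge-\delta^2$. Therefore
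$$\langle w,E(z)\rangle\le\langle w',E(z)\rangle+\delta(1+|w|+|w'|).$$
Since $F_h\ge0$ everywhere and $F_h\le1$ on $c+rB$, we also have $\langle w',z'-c\rangle\ge r|w'|-1$. Because $\xi$ violates (4),
$$\begin{aligned}\langle w',E(z)\rangle+t&\le\delta(1+|w'|)-K\delta(r|w'|-1)+2(D+1)\delta|w'|\\&=(K+1)\delta-\delta|w'|.\end{aligned}$$
Combining these bounds with $|z-c|\le D$ gives
$$\langle w,Mz+b\rangle+t\le(KD+2)\delta\,\sigma(w)<c_1\sigma(w).$$
This contradiction proves (4).

Now let $\xi$ be arbitrary, and let $\xi_V$ be its orthogonal projection onto $V$. By (2) and (4),
$$\delta|\xi_V|\le\max_i|\xi\cdot\psi(z_i,w_i)|+h^\eta|\xi|.$$
By (2) again, $|\xi\cdot\psi(z,w)|\le C|\xi_V|+h^\eta|\xi|$ for the pairs in the statement. ∎

## 3. The algorithm

The algorithm has parameters $R,q\in\mathbb N$, $\alpha\in(0,1]$ and $h_0\in(0,1/2]$. Section 5 removes them. Fix a dense sequence $y_1,y_2,\dots$ in $[-R,R]^d$, for example by listing successively finer dyadic grids.

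A *state* consists of an invertible affine map $T$ with linear part $A$, a level $\ell$, and a scale $h$. It defines the convex function
$$g(y)=1+\frac{f(Ty)-\ell}{h}.$$
One oracle call gives $u=g(y)$ and some $w\in\partial g(y)$. The call defines an affine function of $\theta=(M,b,t)\in\mathbb R^N$, its *residual*:
$$\operatorname{res}_y(\theta)=\frac{\langle w,My+b\rangle+t-\gamma_h(u)u}{\sigma(w)}.$$

**Initialization.** Run the ellipsoid method on $RB$ for $O(d^2\log(1/h_0))$ steps, enough for relative accuracy $h_0^2$ [NY]. Let $x_0$ be its output. Set $\ell=f(x_0)+h_0$, $h=h_0$, and a counter $n=0$.

Next, maintain an ellipsoid $x+A'B$, starting from $RB$. Query the $2d$ points $x\pm A'e_i/(2d)$. If one has value above $\ell$, make a shallow cut with its subgradient and repeat. Each cut retains the points of $\{f\le\ell\}$ and multiplies the volume by a factor below $1$ that depends only on $d$ [GLS]. When all $2d$ values are at most $\ell$, set $Ty=x+A'y/(2d)$.

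**A phase.** Set
$$\lambda=h^\alpha,\quad\Lambda=\log(1/\lambda),\quad\kappa=\lambda^3,\quad J=\lceil\Lambda^3\rceil,\quad s=e^{\Lambda/J}-1.$$
Thus $(1+s)^{-J}=\lambda$.

1. Query $g$ at $y_1,\dots,y_n$. Let $\mathcal L$ be the list of these calls.

2. Let $\theta=(M,b,t)$ minimize $\operatorname{tr}M+\lambda^{-2}t$ over the ellipsoid
$$\Theta=\Big\{\theta:\ R^{-2}|\theta|^2+\lambda^{-12}\sum_{y\in\mathcal L}\operatorname{res}_y(\theta)^2\le2\Big\}.$$

3. Define
$$\Phi(y)=(I+s(M+\kappa I))^{-1}(y-sb),\qquad t'=t+4\kappa,$$
$$\beta_j=t'+(1+s)^{-j}(1-t').$$
Test the inequality
$$g(\Phi^je)\le\beta_j\tag{5}$$
for $j=J$ and every $e\in\{\pm e_1,\dots,\pm e_d\}$, and also for $j=3J$ and $e=e_1$.

4. *Failure.* If a test fails for some $e$, use bisection on the index to find $j$ such that (5) holds at $j$ and fails at $j+1$. (It holds at $0$ by construction.) Append the call at $\Phi^{j+1}e$ to $\mathcal L$ and return to step 2.

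5. *Success.* If all tests pass, replace the state by
$$T_+=T\circ\Phi^J,\qquad\ell_+=\ell+h(\beta_J-1),\qquad h_+=\lambda h.$$
If this phase had a failure, increase $n$ by one. Start the next phase.

Step 2 has a closed-form solution. Powers of $\Phi$ are computed by repeated squaring.

**Theorem 7.** Let $f$ be tame and coercive. For suitable $R$ and $q$, all sufficiently small $\alpha$, and then all sufficiently small $h_0$, the following hold.

- (a) Every phase succeeds after at most $2N=2(d^2+d+1)$ failures.
- (b) After $k$ phases, some queried point satisfies $f-f^*\le3h_0^{(1+\alpha)^k}$.
- (c) The counter $n$ stays below a constant independent of the oracle's choices.

## 4. Proof of Theorem 7

Take $W,r,R_0$ from Lemma 4, now with $F_h(z)=(f(\bar x+h^Wz)-f^*)/h$. Let $g^*=\min g$ and $c_0=\frac12(r/(2d))^d$. Call a state *good* if
$$g(\pm e_i)\le1\ \text{ for all }i,\qquad-2\le g^*\le\tfrac12,\qquad|\det A|\ge c_0h^{\operatorname{tr}W}.$$

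### Choice of parameters

Consider a good state with small $h$. Put $Z(y)=h^{-W}(Ty-\bar x)$, and let $S$ be the linear part of $Z$. Then
$$g=g^*+F_h\circ Z.$$
By Lemma 4(a), $g(y)\le1$ implies $|Z(y)|\le R_0$. Applying this to $\pm e_i$ bounds $S$ and $Z(0)$. Since $|\det S|\ge c_0$, the inverse $S^{-1}$ is bounded too. These bounds depend only on $f$.

Define the *true parameter*
$$\theta^*=(S^{-1}WS,\ S^{-1}WZ(0),\ g^*).$$
Choose $R$ so that $RB\supset\{f\le f^*+1\}$ and, in every such state, $|\theta^*|\le R$ and $Z(RB)\supset(R_0+2)B$. Then choose $\rho$ so that $Z([-R,R]^d)\subset\rho B$ in every such state.

Take $q$ from Lemma 5, take $\eta$ valid for both Lemmas 5 and 6, and take $\alpha\le\eta/8$. From now on, constants and the meaning of "small $h$" may depend on these choices, but not on the state.

Each $w\in\partial g(y)$ has the form $S^{\mathsf T}\tilde w$ with $\tilde w\in\partial F_h(Z(y))$, and $\sigma(w)\asymp\sigma(\tilde w)$. Lemma 5 therefore gives
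$$|\operatorname{res}_y(\theta^*)|\le C\lambda^8\le\lambda^7\qquad\text{if }|Z(y)|\le\rho.\tag{6}$$

There is a fixed $n_0$ such that $Z(y_1),\dots,Z(y_{n_0})$ always form a net as in Lemma 6. If $\theta-\theta^*=(\hat M,\hat b,\hat t)$, the numerator of $\operatorname{res}_y(\theta)-\operatorname{res}_y(\theta^*)$ is
$$\langle\tilde w,S(\hat MZ^{-1}(z)+\hat b)\rangle+\hat t,\qquad z=Z(y).$$
Lemma 6 applies to this expression. For $n\ge n_0$, $|\theta|\le2R$ and $|Z(y)|\le R_0+1$, it gives
$$|\operatorname{res}_y(\theta)-\operatorname{res}_y(\theta^*)|\le C\max_{i\le n}|\operatorname{res}_{y_i}(\theta)-\operatorname{res}_{y_i}(\theta^*)|+C\lambda^8.\tag{7}$$

In the next three lemmas, the state is good and $h$ is small. Every $\theta\in\Theta$ has $|\theta|\le2R$. Whenever $\theta^*\in\Theta$, the choice in step 2 satisfies
$$\operatorname{tr}M+\lambda^{-2}t\le\operatorname{tr}W+\lambda^{-2}g^*,\qquad\text{and so}\qquad t\le g^*+C\lambda^2.\tag{8}$$
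In particular, $t'<1$ and all $\beta_j\le1$. Also $s=O(\Lambda^{-2})$, so $\Phi$ is well defined.

### The two alternatives

**Lemma 8 (a failure exposes a violated equation).** If $\theta^*\in\Theta$, the point $y$ appended in step 4 satisfies
$$|Z(y)|\le R_0+1,\qquad\operatorname{res}_y(\theta)\le-\lambda^3/\sqrt d.$$

*Proof.* Let $y^-=\Phi^je$ and $y=\Phi(y^-)$. Let $u=g(y)$, and let $w$ be the returned subgradient. Since $g(y^-)\le\beta_j\le1$, we have $|Z(y^-)|\le R_0$. Then $|y-y^-|\le Cs$, which gives the first claim.

Put $Y=My+b+\kappa y$, so that $y^-=y+sY$. Convexity gives
$$\langle w,Y\rangle\le(\beta_j-u)/s.$$
If $u\le2$, then $\gamma_h(u)=1$. Using $u>\beta_{j+1}$,
$$\langle w,Y\rangle<(\beta_j-\beta_{j+1})/s=\beta_{j+1}-t'<u-t-4\kappa.$$
If $u>2$, then $\langle w,Y\rangle\le-1/s$, while $t\le1$ and $\gamma_h(u)u\ge0$. In both cases,
$$\langle w,Y\rangle+t-\gamma_h(u)u\le-4\kappa.$$

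The subgradient inequality at $y$, tested at the points $\pm e_i$, gives
$$\langle w,y\rangle\ge u-1+\|w\|_\infty\ge|w|/\sqrt d-3.$$
Hence
$$\sigma(w)\operatorname{res}_y(\theta)\le-4\kappa-\kappa\langle w,y\rangle\le-\kappa(1+|w|/\sqrt d)\le-\kappa\sigma(w)/\sqrt d.\qquad∎$$

**Lemma 9 (failures are few).** Suppose $n+2N+1\le\Lambda$. Then $\theta^*\in\Theta$ throughout the phase, and there are at most $2N$ failures. If $n\ge n_0$, there are none.

*Proof.* Consider the phase up to its first $2N+1$ failures, so that $|\mathcal L|\le\Lambda$. By induction using Lemma 8, every listed call satisfies (6). The quadratic defining $\Theta$ is then at most $1+\Lambda\lambda^2\le2$ at $\theta^*$, so $\theta^*\in\Theta$.

Let $\phi_y$ be the gradient of the affine function $\operatorname{res}_y$. For listed calls, $|\phi_y|\le C$. Put
$$G=R^{-2}I+\lambda^{-12}\sum_{y\in\mathcal L}\phi_y\phi_y^{\mathsf T}.$$
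Since $\theta,\theta^*\in\Theta$, we have $(\theta-\theta^*)^{\mathsf T}G(\theta-\theta^*)\le8$. By Lemma 8 and (6), a new failure point satisfies
$$|\phi_y\cdot(\theta-\theta^*)|\ge\lambda^3/(2\sqrt d).\tag{9}$$
Cauchy–Schwarz gives $\phi_y^{\mathsf T}G^{-1}\phi_y\ge\lambda^6/(32d)$. Appending $y$ therefore multiplies $\det G$ by at least $\lambda^{-6}/(32d)$.

After $2N+1$ failures we would have
$$R^{-2N}\big(\lambda^{-6}/(32d)\big)^{2N+1}\le\det G\le(C\Lambda\lambda^{-12})^N.$$
This implies $e^{6\Lambda}\le C'\Lambda^N$, which is false for small $h$.

Finally, if $n\ge n_0$, then (7) and the definition of $\Theta$ bound the left side of (9) by $C\lambda^6$. So no failure occurs. ∎

**Lemma 10 (a success preserves the geometry).** If $\theta^*\in\Theta$ and all tests pass, the new state satisfies $g_+(\pm e_i)\le1$, $|g_+^*-g^*|\le C\lambda$, and
$$\frac{|\det A_+|}{h_+^{\operatorname{tr}W}}\ge e^{-C/\Lambda}\,\frac{|\det A|}{h^{\operatorname{tr}W}}.$$

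*Proof.* We have $g_+(y)=1+(g(\Phi^Jy)-\beta_J)/\lambda$. The tests at $J$ give the first claim.

The test at $3J$ gives $g^*\le t'+\lambda^3(1-t')$, so $t\ge g^*-C\lambda^3$. Together with (8), this yields
$$|t'-g^*|\le C\lambda^2,\qquad\operatorname{tr}M\le\operatorname{tr}W+C\lambda.$$
Thus $g_+^*=t'+(g^*-t')/\lambda=g^*+O(\lambda)$.

Since $Js=\Lambda+O(1/\Lambda)$ and $Js^2=O(1/\Lambda)$,
$$\begin{aligned}\log\frac{|\det A_+|}{|\det A|}&=-J\log\det(I+s(M+\kappa I))\\&=-\Lambda\operatorname{tr}M+O(1/\Lambda)\ \ge\ -\Lambda\operatorname{tr}W-C/\Lambda.\end{aligned}$$
The last claim follows because $\log(h_+/h)=-\Lambda$. ∎

### Induction over phases

For small $h_0$, the initialization gives $f(x_0)-f^*\le h_0^2\max_{RB}(f-f^*)\le h_0$. Hence $g^*\in[-1,0]$ initially.

The set $\{f\le\ell\}$ lies in $RB$. By Lemma 4(a), its volume is at least $r^dh_0^{\operatorname{tr}W}\operatorname{vol}B$. So the shallow cuts terminate, and the initial state has $g(\pm e_i)\le1$ and $|\det A|\ge2c_0h_0^{\operatorname{tr}W}$.

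In phase $k=0,1,\dots$ we have $h_k=h_0^{(1+\alpha)^k}$, $\Lambda_k=(1+\alpha)^k\Lambda_0$ and $n\le k$. For small $h_0$, it follows that $n+2N+1\le\Lambda_k$ for all $k$. Also,
$$\sum_k\lambda_k\le\sum_k\frac1{\Lambda_k}\le\frac2{\alpha\Lambda_0}.$$
Take $h_0$ so small that the errors in Lemma 10 change $g^*$ by at most $1/2$ in total, and reduce $|\det A|/h^{\operatorname{tr}W}$ by at most a factor $2$ in total. By induction, every state is good and Lemma 9 applies in every phase.

This proves (a). It also proves (c), because $n$ cannot increase beyond $n_0$. Finally, the queried point $Te_1$ satisfies $f(Te_1)\le\ell=f^*+(1-g^*)h\le f^*+3h$, which proves (b). ∎

### Counting oracle calls

A phase makes at most $n+(2N+1)(2d+2+\lceil\log_2(3J)\rceil)$ calls. By (c), at most $n_0$ phases have a failure. Every other phase makes at most $n_0+2d+1$ calls.

In phase $k$ we have $\log J=O(k+1)$. Hence the first $k$ phases make $O(k)$ calls in total, uniformly over the oracle's choices. By (b), accuracy $\varepsilon$ takes $O(L)$ calls, where $L=\log\log(1/\varepsilon)$.

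This constant involves the net size $n_0$. Using only (a) and $n\le k$ gives a second bound that avoids it. For small $\varepsilon$, the number of calls is
$$O\big((L/\alpha)(L/\alpha+d^3+d^2L)\big),$$
with an absolute implied constant.

## 5. The remaining proofs

**Proof of Theorem 1.** For $a\in\mathbb N$, let $f_a(x)=f(x)+\max(|x|-a,0)$. One call for $f$ answers one call for $f_a$. If $a>|\bar x|$, then $f_a$ is tame and coercive, $f_a\ge f$, and $\min f_a=f^*$.

Enumerate the tuples $(a,R,q,1/\alpha,1/h_0)$ of positive integers with $h_0\le1/2$, in order of their largest entry. Run one copy of the algorithm on $f_a$ for each tuple. Give the $i$th copy the calls whose index is an odd multiple of $2^{i-1}$. A copy that meets an undefined step queries the origin from then on.

Some copy satisfies Theorem 7, and it receives a fixed positive fraction of all calls. Thus accuracy $\varepsilon$ is reached in $O(\log\log(1/\varepsilon))$ calls, which is the claimed rate.

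During the first $k$ calls, all lists have length at most $k$, and $\log J=O(k)$ in every copy. The work is therefore polynomial in $d$ and $k$. ∎

**Proof of Corollary 2.** Let $f^*$ now denote the constrained optimal value, and let $\varphi(x_s)<0$. Slater's condition gives a multiplier $\mu\ge0$ with $f+\mu\varphi\ge f^*$. Write $\varphi_+=\max(\varphi,0)$. For $a\ge\mu+1$, the function $f+a\varphi_+$ is tame, has minimum $f^*$, and is at least $f^*+\varphi_+$.

An $\varepsilon$-minimizer $x$ of this function satisfies $\varphi_+(x)\le\varepsilon$ and $f(x)\le f^*+\varepsilon$. Put
$$x'=(1-\tau)x+\tau x_s,\qquad\tau=\frac{\varphi_+(x)}{\varphi_+(x)-\varphi(x_s)}.$$
By convexity, $x'$ is feasible and $f(x')\le f^*+O(\varepsilon)$. Interleave the method of Theorem 1 over all integers $a\ge1$, apply this correction to every query, and keep the best corrected point. ∎

**Proof of Proposition 3.** We use an adversary argument of the kind behind the classical order bounds for root finding [BWW]. Fix a smooth function $\chi$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Start with $f_0(x)=x^2/2$, $z_0=0$ and a small $l_0>0$.

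We maintain two properties. First, $f_k(x)-(x-z_k)^2/2$ is constant on $I_k=[z_k-l_k,z_k+l_k]$. Second, $I_k$ contains none of the first $k$ queries.

Given $x_{k+1}$, choose $a=\pm l_k^3$ so that $|z_k+a-x_{k+1}|\ge l_k^3$. Set
$$f_{k+1}(x)=f_k(x)-a(x-z_k)\chi\Big(\frac{x-z_k}{l_k}\Big),\qquad z_{k+1}=z_k+a,\qquad l_{k+1}=l_k^3/2.$$
Answer the query using $f_{k+1}$. Earlier answers are unchanged, $I_{k+1}\subset I_k$, and both properties persist.

The $k$th perturbation has $C^3$ norm $O(l_k)$. For small $l_0$, the functions $f_k$ therefore converge to a $C^3$ function $f$ with $f''\ge1/2$, which is consistent with all answers. It satisfies (T2) with $m=2$ and $m'=3$.

Its minimizer $\bar x=\lim z_k$ lies in every $I_k$, so $|x_k-\bar x|\ge l_k$. Hence $f(x_k)-f^*\ge l_k^2/4\ge\exp(-C3^k)$. ∎
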